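\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\re}{Re}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\UU}{\mathfrak U}
\newcommand{\Uloc}{\mathfrak U_{\rm loc}}
\newcommand{\aux}{\mathcal A}
\newcommand{\LL}{\mathcal L}
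\newcommand{\KK}{\mathcal K}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Everywhere ergodicity in the XYZ chain\\
and in spin chains with crossing symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ampelogiannis and Doyon showed that short-range quantum lattice models are
ergodic along almost every space-time ray. Their theorem does not decide any
time-like ray chosen in advance, and in particular not the time axis. What
happens along a given ray? We answer this for Baxter's XYZ chain, for all values
of the couplings. Unless the chain is the classical Ising chain, connected
two-point functions tend to zero as $|x|+|t|\to\infty$, with no averaging. This
holds at every non-zero temperature, and more generally in every stationary
Gibbs state of a short-range interaction. The Liouvillian, and every non-trivial
space-time translation, has purely absolutely continuous spectrum on the
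complement of the GNS vector, and the chain returns to equilibrium. The result
includes the fully anisotropic chain, and the easy-axis chain arbitrarily close
to the Ising point. It follows from a general theorem on Yang--Baxter integrable
chains with crossing symmetry. The proof does not use the Bethe ansatz. We
realise transfer matrices as automorphisms of the infinite chain, and show that a
pair of auxiliary spins must displace any conserved observable by exactly two
sites. At the crossing point, however, the pair binds with positive probability
into a singlet that traverses the chain without any effect.
\end{abstract}

\section{Introduction}

This paper deals with the long-time behaviour of infinite quantum spin chains
with nearest-neighbour interactions, in the $C^*$ algebraic framework \cite{BR}.
Its starting point is the almost everywhere ergodicity theorem of Ampelogiannis
and Doyon \cite{AD1}, which extends \cite{Doyon} and is applied to hydrodynamics
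in \cite{AD2}. In a short-range lattice model, the average of an observable along
a space-time ray converges to its ensemble average, for almost every speed. That
theorem uses only the locality of the dynamics, and for this reason it cannot
reach a prescribed speed. The speed of most interest is zero, where the question
becomes that of return to equilibrium \cite{Robinson}. The expectation stated in
\cite{AD1} is that in typical interacting models no speed is exceptional, and
that correlations decay without averaging.

The main statement that we prove is that this is the case in the XYZ chain
\begin{equation}\label{eq:XYZ}
 H=\sum_{x\in\Z}\big(J_1\sigma^1_x\sigma^1_{x+1}+J_2\sigma^2_x\sigma^2_{x+1}
 +J_3\sigma^3_x\sigma^3_{x+1}\big)
\end{equation}
if and only if at least two of the three couplings are non-zero. Under this
condition the connected correlation of any two observables vanishes at large
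space-time separation, uniformly in the direction, and the Liouvillian has
absolutely continuous spectrum apart from a simple eigenvalue at zero. The state
may be thermal at any non-zero temperature, or any of the generalised Gibbs
states considered in \cite{AD1}. The same holds for every chain whose $R$-matrix
has difference form, unitarity and crossing symmetry, in the sense of
Definition~\ref{def:crossing}. This includes the Takhtajan--Babujian chains of
arbitrary spin and the spin-$1$ biquadratic chain.

Ergodicity in time is well understood for the XY chain, $J_3=0$, which reduces to
free fermions \cite{Robinson,AB,Araki}. It is also known for small systems
coupled to free reservoirs, where it is derived from the spectrum of the
Liouvillian \cite{JP,BFS}. Marrakchi and Vaes \cite{MV} proved that a generic
faithful normal state on a type III$_1$ factor has an ergodic modular flow, but
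this gives no information on a particular Hamiltonian. The thermalisation
theorems of \cite{HH,PC} take the long-time limit in finite volume. For the
interacting XXZ chain there are form factor series for dynamical correlations
\cite{GKKKS}, whose asymptotics have been analysed in a space-like cone
\cite{GK}. We know of no proof of ergodicity in time, even at infinite
temperature, for the interacting chain with three distinct values of $|J_i|$ or
for the easy-axis chain $|J_3|>|J_1|=|J_2|>0$.

These two regimes fill almost all of the parameter space, and they are our main
concern. They are delicate because they come arbitrarily close to the Ising
chain, in which every spin is frozen. The Ising chain satisfies the Yang--Baxter
equation, so integrability alone cannot imply ergodicity. Moreover, in these
regimes the open chain does carry a conserved observable at its edge, Fendley's
strong zero mode \cite{Fendley}. One has to show that no such observable exists
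in the bulk, with no a priori information on how well localised it would be.

The proof has two parts. The first uses the lattice boost
\cite{Tetelman,SW,Thacker} to show that whatever fails to decay is invariant
under a whole hierarchy of commuting flows. This is the mechanism of the
Howe--Moore theorem \cite{HM}, and boosts have been used for similar purposes in
Galilean and relativistic field theories \cite{NT,JNW}. Thermal states are not
boost invariant, and we replace invariance by an estimate of Mermin--Wagner type
\cite{MW}. The second part contains the main new idea. We regard a transfer
matrix as the automorphism produced by an auxiliary spin that travels through the
infinite chain. An observable conserved by the hierarchy is moved by exactly one
site by each such spin, whatever its rapidity. We then send through the chain two
spins with complex conjugate rapidities, and let them approach the point where
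they fuse \cite{KRS}. There they can form a singlet, which does not move anything.
A general bound for KMS states shows that the singlet occurs with a probability
bounded away from zero, and this is a contradiction. For rays of non-zero speed
we also use that one auxiliary spin carries a bounded amount of information.

Our results give no rate of decay for general observables. They do not cover
ground states, global quenches or non-integrable chains.

The paper is arranged as follows. Section~\ref{sec:setup} describes the chains
and the states, and Section~\ref{sec:overview} states the theorems. In
Section~\ref{sec:transfer} we construct the transfer automorphisms, and in
Section~\ref{sec:boost} we derive the decay estimate from the boost. The fusion
argument and the information bound are in Section~\ref{sec:fusion}. The theorems
are proved in Sections~\ref{sec:projection} and~\ref{sec:mixing}. The appendices
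contain the verification of our hypotheses for the XYZ chain and some routine
facts on almost local observables.

\section{The set-up}\label{sec:setup}

Each site $x\in\Z$ carries the Hilbert space $\C^N$, $N\ge2$. We write
$\UU_\Lambda$ for the $C^*$ algebra of observables supported in
$\Lambda\subset\Z$, with the abbreviations $\UU_{\le m}$ and $\UU_{\ge m}$ for
half-lines. The algebra of local observables is $\Uloc$, its norm completion is
$\UU$, and $\iota_x$ is the translation by $x$ sites to the right. Let
$\mathbb P_r$ be the normalised partial trace over the complement of $[-r,r]$.
The \emph{almost local} observables form the $^*$-algebra $\UU_\infty$ of all $A$
such that
\[
 \norm{A}_p:=\norm A+\sup_{r\ge0}\,(1+r)^p\norm{A-\mathbb P_rA}<\infty
 \qquad\text{for every }p.
\]

An interaction $\Phi$ is called \emph{short-range} if it is translation invariant
and
\begin{equation}\label{eq:short}
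 \sum_{X\ni0}e^{\lambda\diam X}\norm{\Phi(X)}<\infty\qquad\text{for some }\lambda>0.
\end{equation}
It generates a strongly continuous group of automorphisms $\tau^\Phi_t$. The
generator is the closure of the derivation $A\mapsto i\sum_X[\Phi(X),A]$ on
$\Uloc$ \cite[Theorem 6.2.4]{BR}. We use the Lieb--Robinson bound in the
following form \cite{NSY}: there are $\mu,v_{LR}>0$ such that for every
$A\in\Uloc$,
\begin{equation}\label{eq:LR}
 \norm{\tau^\Phi_t(A)-\mathbb P_r\tau^\Phi_t(A)}\le C_A\,e^{-\mu(r-v_{LR}|t|)}.
\end{equation}

The physical time evolution $\tau$ is generated by $H=\sum_xh_x$, where $h_x$ is
a fixed self-adjoint matrix $h$ acting on the sites $x,x+1$. Subscripts on
matrices indicate the tensor factors on which they act, and $\mathsf P$ is the
flip on $\C^N\otimes\C^N$.

\begin{defn}[Integrable chain with crossing]\label{def:crossing}
The chain is \emph{integrable with crossing} if there is a meromorphic function
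$R$ on $\C$, with values in $\End(\C^N\otimes\C^N)$, such that the following
hold, with $L(u):=\mathsf PR(u)$.
\begin{enumerate}
\item[(R1)] $R(0)=1$, $R'(0)=h$, $R(u)R(-u)=1$ and $R(u)^*=R(\bar u)$.
\item[(R2)] $R_{23}(u)R_{12}(u+v)R_{23}(v)=R_{12}(v)R_{23}(u+v)R_{12}(u)$.
\item[(R3)] There is $\eta>0$ such that $R$ has no pole in $(-\eta,\eta]$, the
matrix $\Pi:=R(\eta)$ is a projection of rank one, and
$\Pi_{12}L_{13}(\eta/2)L_{23}(-\eta/2)\Pi_{12}$ is a scalar multiple of $\Pi_{12}$.
\end{enumerate}
\end{defn}

By (R1), $R$ is unitary on the imaginary axis and so has no pole there. On
$(-\eta,\eta)$ it is self-adjoint and invertible, hence positive definite by
continuity.

\begin{remark}\label{rem:schur}
The last condition in (R3) says that the quantum determinant is a scalar. It is
automatic if $R(u)$ commutes with $g\otimes g$ for all $g$ in an irreducible set
of unitaries on $\C^N$. Indeed, the operator in question has the form
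$\Pi\otimes Y$, and $Y$ then commutes with every such $g$.
\end{remark}

\begin{defn}[Generalised Gibbs state]\label{def:GGE}
A state $\omega$ is a \emph{generalised Gibbs state} of the chain if it is
$\tau$-invariant and is a $(\tau',1)$-KMS state for the evolution
$\tau'=\tau^{\Phi'}$ of some short-range interaction $\Phi'$. The generator of
$\tau'$ is denoted by $\delta'$.
\end{defn}

In one dimension $\tau'$ has exactly one KMS state \cite[Theorem 6.2.47]{BR}. This
state is therefore translation invariant, and it is $\tau$-invariant whenever
$\tau'$ commutes with $\tau$. The definition thus includes the thermal states at
every inverse temperature $\beta\in\R$, and all the KMS states of the chain
admitted in \cite{AD1}.

Let $(H_\omega,\pi_\omega,\Omega)$ be the GNS representation of $\omega$. We write
$A\Omega$ for $\pi_\omega(A)\Omega$. Space-time translations are implemented by the
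unitaries
\[
 U_\omega(x,t)=S^xe^{it\LL},\qquad U_\omega(x,t)A\Omega=\iota_x\tau_t(A)\Omega ,
\]
where $\LL$ is the Liouvillian. We need the following standard facts.

\begin{prop}\label{prop:KMS}
Let $\omega$ be a generalised Gibbs state.
\begin{enumerate}
\item[(a)] For every $A\in\UU$, the quantity $|\omega(AB)-\omega(A)\omega(B)|$
tends to $0$ as $r\to\infty$, uniformly over $B\in\UU_{\Z\setminus[-r,r]}$ with
$\norm B\le1$. In particular $S^x\to0$ weakly on $\Omega^\perp$ as $|x|\to\infty$.
\item[(b)] The state is faithful, and $\Omega$ is cyclic for the commutant
$\pi_\omega(\UU)'$. Every automorphism of $\UU$ preserving $\omega$ commutes with
$\tau'$. If $B$ is entire analytic for $\tau'$, then
$\norm{XB\Omega}\le C_B\norm{X\Omega}$ for all $X\in\UU$.
\item[(c)] For $X\in\UU$ and $Y$ in the domain of $\delta'$,
\begin{align}
 |\omega([Y,X])|^2&\le\tfrac12\,\omega(X^*X+XX^*)\,|\omega([Y,\delta'Y])|
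 \qquad\text{if }Y=Y^*,\label{eq:Bog}\\
 -i\,\omega(Y^*\delta'Y)&\ge\omega(Y^*Y)\log\frac{\omega(Y^*Y)}{\omega(YY^*)}.
 \label{eq:EEB}
\end{align}
\item[(d)] The map sending $X\in\UU_{\le0}$ to the functional
$\Theta(X):Y\mapsto\omega(YX)$ on $\UU_{\ge1}$ is a compact operator from
$\UU_{\le0}$ to the dual of $\UU_{\ge1}$.
\end{enumerate}
\end{prop}

\begin{proof}
A unique KMS state is a factor state, which gives (a)
\cite[Theorems 5.3.30 and 2.6.10]{BR}. Part (b) holds because $\pi_\omega$ is
faithful, $\Omega$ is separating and $\tau'_{-t}$ extends to the modular group
\cite[Corollary 5.3.9 and Theorem 5.3.10]{BR}. In (c), \eqref{eq:Bog} is the
Bogoliubov inequality \cite{GW} and \eqref{eq:EEB} is the energy-entropy
inequality \cite[Theorem 5.3.15]{BR}.

For (d), the terms of $\Phi'$ that meet both half-lines have a norm-convergent
sum. Without them the evolution is a product, and has a product KMS state
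$\omega_-\otimes\omega_+$. By the perturbation theory of KMS states
\cite[Corollary 5.4.5]{BR} and uniqueness, $\omega$ is given by a vector of
$H_{\omega_-}\otimes H_{\omega_+}$. Approximating this vector by finite sums of
product vectors approximates $\Theta$ in norm by maps of finite rank.
\end{proof}

\section{Overview of the main results}\label{sec:overview}

\subsection{Results for general chains with crossing}

Our main theorem removes both the exceptional speeds and the averaging from the
ergodicity theorem of \cite{AD1}.

\begin{theorem}[Everywhere mixing]\label{th:mixing}
Consider an integrable chain with crossing and a generalised Gibbs state
$\omega$. For all $A,B,C\in\UU$,
\begin{equation}\label{eq:mixing}
 \lim_{|x|+|t|\to\infty}\omega\big(B\,\iota_x\tau_t(A)\,C\big)=\omega(A)\,\omega(BC).
\end{equation}
Equivalently, $\pi_\omega(\iota_x\tau_tA)\to\omega(A)1$ in the weak operator topology.
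\end{theorem}

The results of \cite{AD1} rest on the fact that for almost every ray, $\Omega$ is
the only invariant vector of the translation along that ray. Here we can exclude,
for every ray, all other eigenvectors as well as singular continuous spectrum.

\begin{theorem}[Spectrum]\label{th:spectrum}
Under the assumptions of Theorem~\ref{th:mixing}, for every $(x,t)\neq(0,0)$ the
unitary $U_\omega(x,t)$ has purely absolutely continuous spectrum on
$\Omega^\perp$. In particular $0$ is a simple eigenvalue of $\LL$, and $\LL$ is
purely absolutely continuous on $\Omega^\perp$.
\end{theorem}

\begin{corollary}[Return to equilibrium and everywhere ergodicity]\label{cor:return}
Under the same assumptions, let $A\in\UU$.
\begin{enumerate}
\item[(i)] For every state $\varphi$ given by a density matrix on $H_\omega$, we have
$\varphi(\iota_x\tau_tA)\to\omega(A)$ as $|t|\to\infty$, uniformly in $x$.
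\item[(ii)] For \textbf{every} speed $v\in\R$ and every frequency $f\in\R$, in the
strong operator topology,
\[
 \lim_{T\to\infty}\frac1T\int_0^Te^{ift}
 \Big(\pi_\omega\big(\iota_{\lfloor vt\rfloor}\tau_tA\big)-\omega(A)\Big)\,dt=0 .
\]
\end{enumerate}
\end{corollary}

Part (i) applies to the state obtained from $\omega$ by any operation or
measurement in a finite region, and to the Gibbs state of any local perturbation
of the Hamiltonian, however strong.

The essential step is again a statement about invariant vectors, but for a
different family of flows. Let $Q_1=i\sum_x[h_{x+1},h_x]$, which up to a sign is
the total energy current. It commutes with $H$, and we will see that its flow
preserves $\omega$.

\begin{theorem}[Projection]\label{th:projection}
Under the assumptions of Theorem~\ref{th:mixing}, let $(a,b)\in\R^2$ be non-zero.
The only vectors of $H_\omega$ invariant under the evolution generated by
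$aH+bQ_1$ are the multiples of $\Omega$.
\end{theorem}

\subsection{Results for the XYZ chain and other examples}

\begin{theorem}[XYZ chain]\label{th:XYZ}
Consider the chain \eqref{eq:XYZ} with $J_1,J_2,J_3\in\R$, and any generalised
Gibbs state $\omega$, for instance the thermal state at any $\beta\in\R$. If at
least two couplings are non-zero, the conclusions of Theorems~\ref{th:mixing}
and~\ref{th:spectrum} and of Corollary~\ref{cor:return} hold. Otherwise the time
evolution is not ergodic in $\omega$.
\end{theorem}

\textbf{Thus, in the XYZ family, the set of exceptional speeds is empty except for
the classical Ising chain.} An arbitrarily small second coupling unfreezes every
observable, at every non-zero temperature. The proof, in
Appendix~\ref{app:XYZ}, is a check of (R1)--(R3) for Baxter's eight-vertex
$R$-matrix.

Here are two further families, both covered by Remark~\ref{rem:schur}. For spin
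$s$, let $\Pi_j$ be the projection onto total spin $j$. The Takhtajan--Babujian
chain has $\eta=1$ and \cite{KRS}
\begin{equation}\label{eq:TB}
 R(u)=\sum_{j=0}^{2s}\ \prod_{l=1}^{j}\frac{l-u}{l+u}\ \Pi_j .
\end{equation}
For $N=2\cosh\eta\ge3$, let $\Pi$ project onto $\sum_j|j\rangle\otimes|j\rangle$.
The Temperley--Lieb chain has the $O(N)$ invariant $R$-matrix \cite{Jones}
\[
 R(u)=\Pi+\frac{\sinh(\eta-u)}{\sinh(\eta+u)}\,(1-\Pi).
\]
For $N=3$ this is the spin-$1$ biquadratic chain.

\begin{remark}[Magnetic fields]
Let $\gamma_t$ be conjugation by the same unitary group $e^{itm}$ on every site,
and suppose that $\gamma$ commutes with $\tau$ and preserves $\omega$. Then
$H_\omega$ is a direct sum of eigenspaces of $\gamma$. On each of them, replacing
$\tau_t$ by $\tau_t\gamma_t$ multiplies $U_\omega(x,t)$ by a phase. Hence
Theorems~\ref{th:mixing} and~\ref{th:spectrum} and Corollary~\ref{cor:return} also
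hold for $\tau_t\gamma_t$. This covers the thermal states of the XXZ chain, with
$J_1=J_2\ne0$, in an arbitrary longitudinal field.
\end{remark}

\section{Transfer matrices as automorphisms of the infinite chain}\label{sec:transfer}

\subsection{Probes}

A \emph{probe} is an invertible operator $W$ on $\aux\otimes\C^N$, where the
auxiliary Hilbert space $\aux$ has finite dimension. Let $W_x$ denote $W$ acting
on $\aux$ and the site $x$. Put
\[
 M_{m,n}=W_nW_{n-1}\cdots W_m ,
\]
with an empty product equal to $1$. Let $E$ be the normalised partial trace over
$\aux$. We identify $\UU$ with $1\otimes\UU\subset\End\aux\otimes\UU$. The
following term is borrowed from the theory of quantum channels with memory
\cite{KW}.

\begin{defn}[Forgetful probe]
The probe is \emph{forgetful} if
$\norm{(1-E)(M_{1,n}\,e\,M_{1,n}^{-1})}\to0$ as $n\to\infty$, for every
$e\in\End\aux$.
\end{defn}

Fix a basis $(e_\alpha)$ of the traceless matrices on $\aux$, and write
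\[
 (1-E)\big(M_{1,n}\,e_\alpha M_{1,n}^{-1}\big)=\sum_\beta e_\beta\otimes F^{(n)}_{\beta\alpha},
 \qquad \rho_n=\max_\alpha\sum_\beta\norm{F^{(n)}_{\beta\alpha}} .
\]
Let $Z=EZ+\sum_\alpha e_\alpha\otimes Z_\alpha$ belong to
$\End\aux\otimes\UU_{\le n}$. Then $EZ$ and the $Z_\alpha$ commute with $W_x$ for
$x>n$, so
\begin{equation}\label{eq:product}
 (1-E)\big(M_{n+1,n+l}\,Z\,M_{n+1,n+l}^{-1}\big)
 =\sum_{\alpha,\beta}e_\beta\otimes\iota_n\big(F^{(l)}_{\beta\alpha}\big)Z_\alpha .
\end{equation}

\begin{lem}\label{lem:probe}
\begin{enumerate}
\item[(i)] The forgetful probes on a given space $\aux$ form an open set. For $W$
in this set and $Z\in\End\aux\otimes\Uloc$, the norm limit
\[
 \Gamma_m(Z)=\lim_{n\to\infty}M_{m,n}\,Z\,M_{m,n}^{-1}
\]
exists locally uniformly in $W$ and belongs to $\UU_\infty$. For $A\in\Uloc$, the
observable $T_W(A):=\Gamma_m(A)$ is the same for all $m$ such that
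$A\in\UU_{\ge m}$. Conjugating $W$ by an invertible operator on $\aux$ affects
neither forgetfulness nor $T_W$.
\item[(ii)] If $W$ is forgetful and unitary, the limit
$\Gamma^-_m(Z)=\lim_{l\to-\infty}M_{l,m-1}^*ZM_{l,m-1}$ also exists. Both
$\Gamma_m$ and $\Gamma_m^-$ extend to $^*$-isomorphisms from $\End\aux\otimes\UU$
onto $\UU$, and for $A\in\UU_{[l,n]}$,
\begin{equation}\label{eq:inverse}
 \Gamma_m^{-1}(A)=M_{m,n}^*AM_{m,n},\qquad
 (\Gamma_m^-)^{-1}(A)=M_{l,m-1}AM_{l,m-1}^* .
\end{equation}
The map $T_W=\Gamma_m\circ(\Gamma_m^-)^{-1}$ is an automorphism of $\UU$ that
commutes with translations.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Equation \eqref{eq:product} gives $\rho_{n+l}\le\rho_n\rho_l$. So $W$ is
forgetful if and only if $\rho_n<1$ for some $n$. This condition is open, and it
implies that $\rho_n$ decays exponentially, locally uniformly in $W$. Put
$Z_n=M_{m,n}ZM_{m,n}^{-1}$ and $Y_n=(1-E)Z_n$. By \eqref{eq:product}, $Y_n$ is
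exponentially small. For large $n$,
\[
 Z_{n+1}-Z_n=W_{n+1}Y_nW_{n+1}^{-1}-Y_n .
\]
Hence $Z_n$ converges exponentially fast to an element of $\UU_\infty$. The
remaining statements hold because $A$ commutes with $\End\aux$ and with the $W_x$
to the left of its support, and because $E$ is invariant under conjugations of
$\aux$.

(ii) A sequence $X_n$ satisfies $(1-E)X_n\to0$ if and only if $[X_n,e']\to0$ for
all $e'\in\End\aux$. For unitary $W$ we have
$\norm{[M_{1,n}eM_{1,n}^*,e']}=\norm{[e,M_{1,n}^*e'M_{1,n}]}$. So $W^*$, sent
through the chain from right to left, is forgetful as well, and $\Gamma^-_m$
exists by (i). Both maps are isometric $^*$-homomorphisms. Substituting the
right-hand sides of \eqref{eq:inverse} into their definitions returns $A$, so both
are onto. Finally $\Gamma_m(M_{l,m-1}AM_{l,m-1}^*)=T_W(A)$. Translation covariance
is clear from the definition.
\end{proof}

We will use repeatedly that $\Gamma_m$ is the identity on $\UU_{\le m-1}$ and maps
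$\End\aux\otimes\UU_{\ge m}$ into $\UU_{\ge m}$, while $\Gamma^-_m$ is the identity
on $\UU_{\ge m}$.

\subsection{Probes built from the $R$-matrix}

Moving the flips to the left shows that (R2) is equivalent to
\[
 L_{12}(u-v)L_{13}(u)L_{23}(v)=L_{23}(v)L_{13}(u)L_{12}(u-v).
\]
Multiplying by $\mathsf P_{12}$, or by $\mathsf P_{23}$, and renaming the spaces gives
\begin{align}
 R_{ab}(u-v)L_{ax}(u)L_{bx}(v)&=L_{ax}(v)L_{bx}(u)R_{ab}(u-v),\label{eq:RLL}\\
 L_{ay}(u-v)L_{ax}(u)R_{xy}(v)&=R_{xy}(v)L_{ay}(u)L_{ax}(u-v).\label{eq:LLR}
\end{align}
Let $L(u_1,\dots,u_p)=L_{a_1x}(u_1)\cdots L_{a_px}(u_p)$. This is a probe made of
$p$ auxiliary spins. Its matrix $M_{m,n}$ is the product, in the same order, of
the matrices $M_{m,n}$ of the individual spins.

By (R1), $L(u)^*=L(-\bar u)^{-1}$. So $L(i\theta)$ is unitary for real $\theta$,
and $L(u,-\bar u)^*=L(-\bar u,u)^{-1}$. Together with \eqref{eq:RLL}, this gives
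\begin{equation}\label{eq:form}
 L(u,-\bar u)^*\,R_{a_1a_2}(2\re u)\,L(u,-\bar u)=R_{a_1a_2}(2\re u).
\end{equation}
If $|2\re u|<\eta$, the matrix $R(2\re u)$ is positive, and conjugation by its
square root makes $L(u,-\bar u)$ unitary. In particular
\begin{equation}\label{eq:pair}
 W(u):=G(u)\,L(u,-u)\,G(u)^{-1},\qquad G(u):=R_{a_1a_2}(2u)^{1/2},\qquad 0\le u<\eta/2,
\end{equation}
is a unitary probe.

The next lemma is an operator norm counterpart of the quasi-locality of transfer
matrices in the physical strip. That property was found for the isotropic chain,
in the Hilbert--Schmidt norm, in \cite{IMP}.

\begin{lem}\label{lem:forgetful}
The probe $L(u)$ is forgetful for all $u\in i\R$, and $L(u,-u)$ is forgetful for
all $u\in[0,\eta/2)$.
\end{lem}

\begin{proof}
Let $u_0$ be the value in question. Choose a bounded open rectangle $\mathcal O$
containing the segment from $0$ to $u_0$. Take it so thin that on its closure
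$|2\re u|<\eta$ and none of $\pm u,\pm\bar u$ is a pole of $R$.

We first show that $F^{(n)}_{\beta\alpha}(u)$ is bounded on $\mathcal O$,
uniformly in $n$. For the single spin consider the larger probe $L(u,-\bar u)$,
and for the pair consider $L(u,-u,-\bar u,\bar u)$. The first is conjugate to a
unitary by \eqref{eq:form}. By \eqref{eq:RLL}, the unitary
$R_{a_2a_3}(\bar u-u)$ conjugates the second into $L(u,-\bar u,-u,\bar u)$. This is
a product of two probes of the form \eqref{eq:form}, so it too is conjugate to a
unitary. All the conjugating matrices act on the auxiliary space, and they and
their inverses are bounded on $\mathcal O$. Hence the matrices $M_{1,n}^{\pm1}$ of
the larger probe are bounded uniformly in $n$ and $u\in\mathcal O$. The added spins
stand to the right in the product, and they commute with any $e$ acting on the
original spins. So $M_{1,n}eM_{1,n}^{-1}$ is the same for the larger probe as for
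the original one, and the bound follows.

At $u=0$ each $L$ is a flip. After two steps any operator on the auxiliary space
has been deposited on the chain, so $F^{(2)}(0)=0$. By \eqref{eq:product}, the
holomorphic function $F^{(n)}_{\beta\alpha}$ vanishes at $0$ to order at least
$\lfloor n/2\rfloor$. Let $\psi$ map $\mathcal O$ conformally onto the unit disc,
with $\psi(0)=0$. The Schwarz lemma gives
\[
 \norm{F^{(n)}_{\beta\alpha}(u_0)}\le C\,|\psi(u_0)|^{\lfloor n/2\rfloor}\longrightarrow0 .\qedhere
\]
\end{proof}

We write $T_u=T_{L(u)}$ and $T^{(2)}_u=T_{L(u,-u)}$. For local $A$, the function
$T_u(A)$ is holomorphic near $i\R$, and $T_u^{(2)}(A)$ is holomorphic near
$[0,\eta/2)$. For real $\theta$ and $0\le u<\eta/2$, the maps $T_{i\theta}$ and
$T^{(2)}_u=T_{W(u)}$ are automorphisms of $\UU$.

The order of vanishing of $F^{(n)}$ has a further consequence. Modulo any fixed
power of $u$, the operator $M_{m,n}AM_{m,n}^{-1}$ is independent of $n$, and
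trivial on the auxiliary space, once $n$ is large. So the Taylor coefficients of
$T_u(A)$ at $0$ are local. The factorisation of $M_{m,n}$ into single spins then
gives, for the Taylor series acting on $\Uloc[[u]]$,
\begin{equation}\label{eq:formal}
 T_0=\iota_1,\qquad T^{(2)}_u=T_u\,T_{-u}.
\end{equation}

\subsection{The boost and the hierarchy}

Define $^*$-derivations of $\Uloc$ by
\[
 \delta_0=i\sum_x[h_x,\cdot\,],\qquad \delta_K=i\sum_xx\,[h_x,\cdot\,],\qquad
 \delta_{n+1}=[\delta_K,\delta_n].
\]
Here $\delta_K$ is the boost, and $\delta_1=i[Q_1,\cdot\,]$. Note that
\begin{equation}\label{eq:Kshift}
 \delta_K\,\iota_x=\iota_x(\delta_K+x\delta_0).
\end{equation}
The next lemma is classical \cite{Sutherland,Tetelman,SW,Thacker}; see also
\cite{Hokkyo}. We prove it in the form that we need.

\begin{lem}\label{lem:hierarchy}
The derivations $\delta_n$ commute with each other, and each comes from a
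translation invariant interaction of finite range. As formal power series,
\begin{equation}\label{eq:ODE}
 \partial_uT_u=-i\,\delta(u)\,T_u,\qquad \delta(u):=\sum_{n\ge0}\frac{(-iu)^n}{n!}\,\delta_n .
\end{equation}
\end{lem}

\begin{proof}
Write $L_x=L_{ax}(u)$, and let a prime denote $\partial_u$. Differentiating
\eqref{eq:LLR} at $v=0$ gives
$[h_x,L_{x+1}L_x]=L_{x+1}L_x'-L_{x+1}'L_x$. For $M=L_n\cdots L_m$, summation gives
\begin{align*}
 \sum_{x=m}^{n-1}[h_x,M]&=ML_m^{-1}L_m'-L_n'L_n^{-1}M,\\
 \sum_{x=m}^{n-1}x\,[h_x,M]&=M'+(m-1)ML_m^{-1}L_m'-nL_n'L_n^{-1}M .
\end{align*}
Take $A$ local, $m$ strictly to the left of its support, and work modulo a fixed
power of $u$ with $n$ large. Then $L_m^{-1}L_m'$ commutes with $A$, and
$L_n'L_n^{-1}$ commutes with $MAM^{-1}=T_u(A)$. The boundary terms therefore drop
out of the commutators with $MAM^{-1}$, and we obtain
\[
 [\delta_0,T_u]=0,\qquad \partial_uT_u=-i\,[\delta_K,T_u].
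\]
Hence $T_u=e^{-iu\delta_K}\iota_1e^{iu\delta_K}$. Since
$\delta(u)=e^{-iu\delta_K}\delta_0e^{iu\delta_K}$, equation \eqref{eq:ODE} follows
from \eqref{eq:Kshift}.

Conjugating $[\delta_0,T_{u-v}]=0$ by $e^{-iv\delta_K}$ gives $[\delta(v),T_u]=0$.
At $u=0$ this says that each $\delta_n$ commutes with $\iota_1$. Differentiating
in $u$ gives $[\delta(v),\delta(u)]=0$.

Finally, $\delta_n=i\sum_x[\delta_K^n(h_x),\cdot\,]$, and $\delta^n_K(h_x)$ is
self-adjoint with support in $[x-n,x+n+1]$. Expand the formal sum
$\sum_x\delta_K^n(h_x)$ in products of traceless one-site matrices, and drop the
constant. This gives an interaction of finite range. Its coefficients are
determined by $\delta_n$, so it is translation invariant.
\end{proof}

By a \emph{charge} we mean a finite real linear combination
$\delta=\sum c_n\delta_n$. We write $\tau^\delta$ for its evolution, and
$\delta^+=[\delta_K,\delta]=\sum c_n\delta_{n+1}$. These evolutions commute with
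each other, and
\begin{equation}\label{eq:boost}
 \delta_K\,\iota_x\tau^\delta_t(A)=\iota_x\tau^\delta_t\big(\delta_KA+(x\delta_0+t\delta^+)A\big),
 \qquad A\in\Uloc .
\end{equation}
The routine justification is in Appendix~\ref{app:local}.

\section{Decay inside the light-cone from the Bogoliubov inequality}\label{sec:boost}

From now on $\omega$ is a generalised Gibbs state. On an interval of length $r$
the boost has norm of order $r^2$. The next lemma shows that its effect on
$\omega$ is only of order $\sqrt r$.

\begin{lem}\label{lem:MW}
There is a constant $C$ such that for all $X\in\UU_\infty$ and all integers $r\ge1$,
\[
 |\omega(\delta_KX)|\le C\sqrt r\,\big(\norm{X\Omega}+\norm{X^*\Omega}\big)
 +\sum_{|y|>r}|y|\,\norm{[h_y,X]} .
\]
\end{lem}

\begin{proof}
Let $f(y)=y$ for $|y|\le r$, let $f(y)=0$ for $|y|\ge2r$, and interpolate linearly
in between. Put $Y=\sum_yf(y)h_y$. Then $\norm{\delta_KX-i[Y,X]}$ is bounded by the
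last sum in the statement. By \eqref{eq:Bog} it suffices to show that
$|\omega([Y,\delta'Y])|\le Cr$.

Let $c(z)=\omega([h_0,\delta'h_z])$, which decays exponentially by
\eqref{eq:short}. By invariance of $\omega$ under space and time translations,
\[
 \sum_zc(z)=\sum_z\omega([h_{-z},\delta'h_0])=-i\,\omega(\delta_0\delta'h_0)=0 .
\]
Therefore
\[
 \omega([Y,\delta'Y])=\sum_{y,z}f(y)f(y+z)\,c(z)=-\frac12\sum_{y,z}\big(f(y+z)-f(y)\big)^2c(z).
\]
The claim follows from $\sum_y(f(y+z)-f(y))^2\le4rz^2$.
\end{proof}

\begin{prop}\label{prop:decay}
For every charge $\delta$, every $A\in\Uloc$ and every $B\in\UU_\infty$, there is a
constant $C$ such that for all $(x,t)\in\Z\times\R$,
\begin{equation}\label{eq:decay}
 \big|\omega\big(B\,\iota_x\tau^\delta_t((x\delta_0+t\delta^+)A)\big)\big|\le C\,(1+|x|+|t|)^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
Let $X=B\,\iota_x\tau^\delta_t(A)$. By \eqref{eq:boost} and the Leibniz rule, the
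expectation in \eqref{eq:decay} differs from $\omega(\delta_KX)$ by at most
$\norm{\delta_KB}\norm A+\norm B\norm{\delta_KA}$. Apply Lemma~\ref{lem:MW} with $r$
the least integer greater than $2(|x|+v_{LR}|t|)$. For $|y|>r$, \eqref{eq:LR} gives
\[
 \norm{[h_y,X]}\le\norm{[h_y,B]}\,\norm A+Ce^{-\mu|y|/2}.
\]
So the sum over $|y|>r$ is bounded independently of $x$ and $t$.
\end{proof}

\begin{corollary}\label{cor:invariance}
The state $\omega$ is invariant under $\tau^\delta$ for every charge $\delta$,
under $T_{i\theta}$ for $\theta\in\R$, and under $T_u^{(2)}$ for $0\le u<\eta/2$.
\end{corollary}

\begin{proof}
For local $A$, the function $t\mapsto\tau_t^\delta(A)$ is real analytic
\cite[Theorem 6.2.4]{BR}. So $\omega$ is $\tau^\delta$-invariant if and only if
$\omega\circ\delta=0$ on $\Uloc$. If this holds for $\delta$, then \eqref{eq:decay}
with $B=1$ and $x=0$ gives $|t\,\omega(\delta^+A)|\le C(1+|t|)^{1/2}$, so it holds
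for $\delta^+$. By induction $\omega\circ\delta_n=0$ for all $n$. By
\eqref{eq:ODE} and \eqref{eq:formal}, the Taylor series of $\omega(T_uA)$ and
$\omega(T^{(2)}_uA)$ both equal the constant $\omega(A)$. Analytic continuation
concludes the proof.
\end{proof}

All these automorphisms are therefore implemented by unitaries on $H_\omega$ that
fix $\Omega$ and commute with $S$. We write $V_\theta$ for the unitary implementing
$T_{i\theta}$, and $V_u^{(2)}$ for the one implementing $T_u^{(2)}$. Let
$\KK(\delta)\subset H_\omega$ be the space of $\tau^\delta$-invariant vectors.

\begin{corollary}\label{cor:ladder}
For every charge $\delta$ and every $k\ge1$,
\begin{equation}\label{eq:kernel}
 \KK(\delta)=\big(\delta^k(\Uloc)\,\Omega\big)^\perp .
\end{equation}
Moreover $\KK(\delta)\subset\KK(\delta^+)$.
\end{corollary}

\begin{proof}
The inclusion $\subset$ in \eqref{eq:kernel} is clear. Let $\Psi$ belong to the
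right-hand side, and let $A$ be local. The real analytic function
$t\mapsto\langle\Psi,\tau^\delta_t(A)\Omega\rangle$ is then a polynomial. It is
bounded, hence constant, and so $\Psi\in\KK(\delta)$.

By \eqref{eq:decay} with $x=0$, the vectors $\tau_t^\delta(\delta^+A)\Omega$ tend
weakly to $0$ as $t\to\infty$. So every $\Psi\in\KK(\delta)$ is orthogonal to
$\delta^+(A)\Omega$ for all local $A$, and \eqref{eq:kernel} gives
$\Psi\in\KK(\delta^+)$.
\end{proof}

\section{Fusion and transport in a generalised Gibbs state}\label{sec:fusion}

Nothing so far distinguishes our chains from the Ising chain, for which
$R(u)=\exp(u\,\sigma^3\otimes\sigma^3)$ satisfies (R1) and (R2), and $\delta_1=0$.
The crossing condition enters in this section. Call a probe \emph{admissible} if
it is unitary and forgetful, and $\omega\circ T_W=\omega$.

\subsection{Every auxiliary state is occupied}

The functional $e\mapsto\omega(\Gamma_m(e))$ is the state of the probe just before
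it meets the site $m$. It does not depend on $m$. We need a lower bound on this
state that stays uniform when the probe becomes nearly reducible, as it does at
the crossing point.

\begin{lem}\label{lem:occupation}
For every $d$ there is $p>0$, depending only on $d$, $N$ and $\Phi'$, with the
following property. For every admissible probe with $\dim\aux=d$ and every unit
vector $\xi\in\aux$,
\[
 \omega\big(\Gamma_1(|\xi\rangle\langle\xi|)\big)\ge p .
\]
\end{lem}

\begin{proof}
In this proof, constants depend only on $d$, $N$ and $\Phi'$. By
Proposition~\ref{prop:KMS}(b), $T_W=\Gamma_m(\Gamma_m^-)^{-1}$ commutes with
$\tau'$. Hence
\[
 D_m:=\Gamma_m^{-1}\,\delta'\,\Gamma_m=(\Gamma^-_m)^{-1}\,\delta'\,\Gamma^-_m .
\]
This is a $^*$-derivation of $\End\aux\otimes\UU$. Its domain contains
$\End\aux\otimes\Uloc$, since $\UU_\infty$ lies in the domain of $\delta'$. For a
unitary $w$ acting on the single site $x$,
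\begin{equation}\label{eq:Dw}
 D_m(w)=\begin{cases}\Gamma_m^{-1}(\delta'w),&x<m,\\
 (\Gamma^-_m)^{-1}(\delta'w),&x\ge m.\end{cases}
\end{equation}
We will show that $D_1$ is bounded on $\End\aux$ by a constant.

\emph{Step 1: reduction to a matrix on $\aux$.} Let $\E_x$ and $\E$ be the
normalised partial traces over the site $x$ and over the whole chain. The map
$\E D_1$ is a $^*$-derivation of $\End\aux$. So it equals $i[\kappa,\cdot\,]$ for a
unique traceless self-adjoint $\kappa\in\End\aux$.

Let $e\in\End\aux$ with $\norm e\le1$. Since $[e,w]=0$, we have
$[D_1e,w]=-[e,D_1w]$. For $x\le0$, \eqref{eq:Dw} and \eqref{eq:short} give
\[
 \norm{[e,D_1w]}\le2\dist(\delta'w,\UU_{\le0})\le Ce^{-\lambda|x|},
\]
because $\Gamma_1^{-1}$ is isometric and fixes $\UU_{\le0}$ pointwise. For $x\ge1$
the same bound follows using $\Gamma_1^-$ and $\UU_{\ge1}$. Averaging over $w$ gives
$\norm{(1-\E_x)D_1e}\le Ce^{-\lambda|x|}$. Summing over $x$,
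\begin{equation}\label{eq:step1}
 \norm{D_1e-i[\kappa,e]}\le C .
\end{equation}

\emph{Step 2: an equation for $\kappa$.} Let $\E'$ be the normalised partial trace
over all sites except the site $1$. For $m=1,2$, the map $\E'D_m$ is a
$^*$-derivation of the matrix algebra $\End\aux\otimes\UU_{\{1\}}$. So it equals
$i[\kappa_m,\cdot\,]$ for a unique traceless self-adjoint $\kappa_m$. By translation
covariance $\E D_2=\E D_1$ on $\End\aux$, and hence $\E_1\kappa_m=\kappa$ for both
values of $m$. Thus, with $dw$ the Haar probability measure on the unitaries of
the site $1$,
\begin{equation}\label{eq:Zm}
 Z_m:=\kappa_m-\kappa=i\int w^*\,\E'D_m(w)\,dw .
\end{equation}
We identify $W$ with $W_1$. From $\Gamma_1=\Gamma_2\circ\Ad W$ we get
$D_1=\Ad W^*\circ D_2\circ\Ad W$. Since $\Ad W$ commutes with $\E'$, this gives
$\kappa_1=W^*\kappa_2W$, that is,
\begin{equation}\label{eq:kW}
 [\kappa,W]=WZ_1-Z_2W .
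\end{equation}

\emph{Step 3: the spectrum of $\kappa$ has no large gap.} Let $q$ be any orthogonal
projection on $\aux$, and put $\varepsilon=\norm{[q,W]}=\norm{[q,W^*]}$. For $w$ on
the site $1$ we have $\delta'w=i\sum_{X\ni1}[\Phi'(X),w]$. By \eqref{eq:Dw} and
\eqref{eq:inverse}, $D_m(w)$ is obtained for $m=1,2$ by conjugating the term
indexed by $X$ with a product of at most $\diam X$ copies of $W^{\pm1}$. Before
conjugation each term commutes with $q$. So \eqref{eq:short} and \eqref{eq:Zm} give
\[
 \norm{Z_m}\le C,\qquad\norm{[q,Z_m]}\le C\varepsilon .
\]
By \eqref{eq:kW} it follows that
\begin{equation}\label{eq:gap}
 \norm{[q,[\kappa,W]]}\le C\,\norm{[q,W]} .
\end{equation}

Suppose that two consecutive distinct eigenvalues of $\kappa$ differ by $g$. Take
for $q$ the spectral projection of $\kappa$ below this gap. The operator $[q,W]$
has matrix elements only between eigenspaces on opposite sides of the gap. So, in
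the Hilbert--Schmidt norm,
\[
 \norm{[q,[\kappa,W]]}_{HS}=\norm{[\kappa,[q,W]]}_{HS}\ge g\,\norm{[q,W]}_{HS}.
\]
Moreover $[q,W]\ne0$, since otherwise $M_{1,n}qM_{1,n}^*=q$ for all $n$ and the
probe would not be forgetful. The two norms are equivalent in dimension $dN$, so
\eqref{eq:gap} gives $g\le C$. As $\kappa$ is traceless, $\norm\kappa\le C$. With
\eqref{eq:step1} we conclude that
\begin{equation}\label{eq:energy}
 \norm{\delta'\,\Gamma_1(e)}=\norm{D_1e}\le C\norm e,\qquad e\in\End\aux .
\end{equation}

\emph{Step 4: the energy-entropy inequality.} Any orthonormal basis of $\aux$
contains a vector $\xi'$ such that
$a:=\omega(\Gamma_1(|\xi'\rangle\langle\xi'|))\ge1/d$. Let
$b=\omega(\Gamma_1(|\xi\rangle\langle\xi|))$. Apply \eqref{eq:EEB} to
$Y=\Gamma_1(|\xi\rangle\langle\xi'|)$. By \eqref{eq:energy}, $a\log(a/b)\le C$, and
so $b\ge d^{-1}e^{-Cd}$.
\end{proof}

\subsection{The transparent singlet}

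\begin{prop}[Fusion]\label{prop:fusion}
Let $\Psi\in H_\omega$. If $V^{(2)}_u\Psi$ converges in norm as $u\uparrow\eta/2$,
then its limit is $\Psi$.
\end{prop}

\begin{proof}
The probes $W(u)$ of \eqref{eq:pair} are admissible. By compactness we can choose
$u_j\uparrow\eta/2$ such that $W(u_j)$ converges to a unitary $W_*$. We have
$W(u)G(u)=G(u)L(u,-u)$, and $G(u)\to\Pi$ by (R3). Hence
$W_*\Pi=\Pi\,L(\eta/2,-\eta/2)$. Multiplying on the right by $\Pi$ and using (R3)
gives $W_*\Pi=\zeta\Pi$ for a scalar $\zeta$. Since $W_*$ is unitary,
\begin{equation}\label{eq:transparent}
 W_*\Pi=\Pi W_*=\zeta\Pi,\qquad|\zeta|=1 .
\end{equation}

Let $A,A'\in\UU_{[m,n]}$. For the probe $W(u_j)$ put
$\widehat\Pi_j=\Gamma_{n+1}(\Pi)$. This is a projection in $\UU_{\ge n+1}$, and
$\omega(\widehat\Pi_j)\ge p$ by Lemma~\ref{lem:occupation}, with $p$ independent of
$j$ and $n$. Now $T^{(2)}_{u_j}(A)=\Gamma_{n+1}(M_{m,n}AM_{m,n}^*)$ and
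$A=\Gamma_{n+1}(A)$. So by \eqref{eq:transparent}, for fixed $n$,
\[
 \big\|\widehat\Pi_j\big(T^{(2)}_{u_j}(A)-A\big)\big\|
 =\big\|\Pi\,(M_{m,n}AM_{m,n}^*-A)\big\|\longrightarrow0\qquad(j\to\infty).
\]
Put $X=A-A'$, which commutes with $\widehat\Pi_j$. Then
\[
 \liminf_j\norm{V^{(2)}_{u_j}A\Omega-A'\Omega}^2
 \ge\liminf_j\norm{\widehat\Pi_jX\Omega}^2
 =\liminf_j\omega(X^*X\,\widehat\Pi_j)\ge p\,\omega(X^*X)-\varepsilon_n ,
\]
where $\varepsilon_n\to0$ as $n\to\infty$ by Proposition~\ref{prop:KMS}(a). The
left-hand side does not depend on $n$, so we may drop $\varepsilon_n$. By density
of $\Uloc\Omega$ and unitarity,
\[
 \liminf_j\norm{V^{(2)}_{u_j}\Psi-\Psi'}\ge\sqrt p\,\norm{\Psi-\Psi'}
 \qquad\text{for all }\Psi,\Psi'\in H_\omega .
\]
Taking for $\Psi'$ the limit of $V_u^{(2)}\Psi$ proves the claim.
\end{proof}

\subsection{A single probe cannot move a vector far}

The following is needed only for rays of non-zero speed.

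\begin{prop}[Bounded transport]\label{prop:transport}
Let $\Psi\perp\Omega$ be a unit vector. There is $\ell_0$ such that
$V_\theta\Psi\ne S^\ell\Psi$ for all $\theta\in\R$ and all integers $\ell$ with
$|\ell|>\ell_0$.
\end{prop}

\begin{proof}
Choose $r\ge1$ and $A\in\UU_{[-r,r]}$ with $\omega(A)=0$, $\norm{A\Omega}=1$ and
$\norm{A\Omega-\Psi}\le1/10$. Suppose that $V_\theta\Psi=S^\ell\Psi$, and write
$T=T_{i\theta}$. Then $\norm{(V_\theta-S^\ell)A\Omega}\le1/5$. Since $V_\theta$
commutes with $S$,
\begin{equation}\label{eq:moved}
 \big|\omega\big(\iota_{\ell+y}(A^*)\,T(\iota_xA)\big)-\omega\big(A^*\iota_{x-y}A\big)\big|\le\tfrac15
 \qquad\text{for all }x,y\in\Z .
\end{equation}

Taking $x=y=0$ gives $|\omega(\iota_\ell(A^*)T(A))|\ge4/5$. But $T(A)$ belongs to
$\UU_{\ge-r}$, has norm $\norm A$ and has zero expectation. By
Proposition~\ref{prop:KMS}(a), $\ell$ is bounded from below independently of
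$\theta$.

For the upper bound, choose an integer $s\ge r$ such that
$|\omega(A^*\iota_xA)|\le1/5$ for $|x|\ge s$. Suppose that $\ell>ns+r$. For
$j=1,\dots,n$ put
\[
 A_j=\iota_{-js}(A)\in\UU_{\le0},\qquad B_j=\iota_{\ell-js}(A^*)\in\UU_{\ge1}.
\]
By \eqref{eq:moved}, $|\omega(B_j\,T(A_j-A_k))|\ge2/5$ for $j\ne k$. Let
$e_{\alpha\beta}$ be matrix units on $\aux=\C^N$. By Lemma~\ref{lem:probe}(ii),
\[
 T(A_j)=\sum_{\alpha,\beta=1}^N\Gamma_1(e_{\alpha\beta})\,A_j^{\alpha\beta},
\]
where the $A_j^{\alpha\beta}\in\UU_{\le0}$ are the entries of
$(\Gamma_1^-)^{-1}(A_j)$ and have norm at most $\norm A$. Since
$B_j\Gamma_1(e_{\alpha\beta})\in\UU_{\ge1}$, we obtain
\[
 \sum_{\alpha,\beta}\big\|\Theta(A_j^{\alpha\beta})-\Theta(A_k^{\alpha\beta})\big\|
 \ge\frac{2}{5\norm A},\qquad j\ne k .
\]
By Proposition~\ref{prop:KMS}(d), the $n$ arrays
$(\Theta(A_j^{\alpha\beta}))_{\alpha,\beta}$ lie in a totally bounded set that does
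not depend on $\theta$. They are uniformly separated, so $n$ is bounded
independently of $\theta$. Hence so is $\ell$.
\end{proof}

\section{Proof of the Projection Theorem \ref{th:projection}}\label{sec:projection}

We have to show that $\KK(a\delta_0+b\delta_1)=\C\Omega$. Since
$\KK(\delta_0)\subset\KK(\delta_1)$, it suffices to treat
$\KK_c:=\KK(\delta_1-c\delta_0)$ for $c\in\R$. This space reduces $S$ and $\LL$.
Fix $E_0>0$, and let $P$ be the orthogonal projection onto the part of $\KK_c$ on
which $|\LL|\le E_0$. As $E_0$ is arbitrary, it is enough to show that $P$ has rank
one.

\emph{The action of the probes on $\KK_c$.} By Corollary~\ref{cor:ladder},
$\KK_c\subset\KK(\delta_{n+1}-c\delta_n)$ for all $n\ge0$. By \eqref{eq:kernel}, for
local $A$,
\[
 P\,\delta_n(A)\Omega=c^nP\,\delta_0(A)\Omega=ic^n\LL P\,A\Omega .
\]
So \eqref{eq:ODE} becomes
$\partial_u\,PT_u(A)\Omega=e^{-icu}\LL\,PT_u(A)\Omega$. Put
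$\phi(u)=\int_0^ue^{-icw}dw$. Solving this equation and using \eqref{eq:formal}, we
find as formal power series
\begin{equation}\label{eq:action}
 PT_u(A)\Omega=e^{\phi(u)\LL}SP\,A\Omega,\qquad
 PT^{(2)}_u(A)\Omega=e^{(\phi(u)+\phi(-u))\LL}S^2P\,A\Omega .
\end{equation}
The right-hand sides are entire, because $\LL P$ is bounded. By
Lemma~\ref{lem:forgetful} and analytic continuation, the first identity holds for
all $u\in i\R$ and the second for all $u\in[0,\eta/2)$. There
$\phi(i\theta)=it_1(\theta)$ and $\phi(u)+\phi(-u)=it_2(u)$, with the real times
\[
 t_1(\theta)=\int_0^\theta e^{cs}\,ds,\qquad t_2(u)=-2\int_0^u\sin(cs)\,ds .
\]
By density, $PV_\theta=e^{it_1(\theta)\LL}SP$ and
$PV_u^{(2)}=e^{it_2(u)\LL}S^2P$. Let $\Psi=P\Psi$. Then
$\norm{PV_\theta\Psi}=\norm\Psi=\norm{V_\theta\Psi}$, so $PV_\theta\Psi=V_\theta\Psi$,
and likewise for $V_u^{(2)}$. Therefore
\begin{equation}\label{eq:rigid}
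 V_\theta\Psi=e^{it_1(\theta)\LL}S\,\Psi,\qquad V^{(2)}_u\Psi=e^{it_2(u)\LL}S^2\,\Psi .
\end{equation}

\emph{The contradiction.} Suppose that the range of $P$ contains a unit vector
$\Psi\perp\Omega$. By \eqref{eq:rigid}, $V_u^{(2)}\Psi$ converges as
$u\uparrow\eta/2$. Proposition~\ref{prop:fusion} gives
\begin{equation}\label{eq:glider}
 e^{it_*\LL}S^2\Psi=\Psi,\qquad t_*:=t_2(\eta/2).
\end{equation}

\textit{Case 1: $t_*=0$.} This includes $c=0$, which corresponds to the time axis.
Here $S^2\Psi=\Psi$, which contradicts Proposition~\ref{prop:KMS}(a).

\textit{Case 2: $t_*\neq0$.} The range of $t_1$ contains a half-line. So there are
integers $j$ with $|j|$ arbitrarily large, and $\theta_j\in\R$, such that
$t_1(\theta_j)=-jt_*$. By \eqref{eq:rigid} and \eqref{eq:glider},
$V_{\theta_j}\Psi=S^{2j+1}\Psi$. This contradicts Proposition~\ref{prop:transport}.

Since the range of $P$ contains $\Omega$, it equals $\C\Omega$. \qed

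\section{Proofs of the Mixing and Spectral Theorems \ref{th:mixing},
\ref{th:spectrum}}\label{sec:mixing}

\begin{proof}[Proof of Theorem \ref{th:mixing}]
Let $s_j=|x_j|+|t_j|\to\infty$. Passing to a subsequence, we may assume that
$(x_j,t_j)/s_j\to(a,b)\ne(0,0)$. Divide \eqref{eq:decay}, with $\delta=\delta_0$, by
$s_j$. This shows that for every local $A$,
\[
 U_\omega(x_j,t_j)\,(a\delta_0+b\delta_1)(A)\,\Omega\longrightarrow0\quad\text{weakly}.
\]
By Theorem~\ref{th:projection} and \eqref{eq:kernel}, the vectors
$(a\delta_0+b\delta_1)(A)\Omega$ are dense in $\Omega^\perp$. Every sequence going to
infinity has such a subsequence, so $U_\omega(x,t)$ converges weakly to the
projection onto $\Omega$ as $|x|+|t|\to\infty$. For $A\in\UU$, $\Psi\in H_\omega$ and
$C'\in\pi_\omega(\UU)'$,
\[
 \langle\Psi,\pi_\omega(\iota_x\tau_tA)\,C'\Omega\rangle
 =\langle C'^*\Psi,U_\omega(x,t)A\Omega\rangle\longrightarrow\omega(A)\,\langle\Psi,C'\Omega\rangle .
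\]
The vectors $C'\Omega$ are dense by Proposition~\ref{prop:KMS}(b), and the theorem
follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:spectrum}]
Fix $(x,t)\neq(0,0)$, and put $\alpha=\iota_x\tau_t$ and
$\delta=x\delta_0+t\delta_1$. By \eqref{eq:boost},
\begin{equation}\label{eq:discrete}
 \delta_K\alpha^n=\alpha^n(\delta_K+n\delta)\qquad\text{on }\Uloc,\quad n\in\Z .
\end{equation}
Let $A=\delta(A_0)$ with $A_0$ local, so that $A^*=\delta(A_0^*)$. By
Proposition~\ref{prop:decay},
\begin{equation}\label{eq:half}
 |\omega(A^*\alpha^n(A))|+|\omega(A\,\alpha^n(A^*))|\le C(1+|n|)^{-1/2}.
\end{equation}
This just fails to be square summable, and we now improve it.

Let $B$ be the average of $\tau'_s(B_0)$ against a centred Gaussian in $s$, with
$B_0$ local. Then $B\in\UU_\infty$ by \eqref{eq:LR}, and $B^*$ is entire analytic for
$\tau'$. The vectors $B^*\Omega$ obtained in this way are dense. Put
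$c_n=\omega(B\,\alpha^n(\delta A))$.

Let $M\ge1$, and let $(z_n)$ be supported in $M\le|n|<2M$ with $\sum|z_n|^2=1$. Put
$Y=\sum z_n\alpha^n(A)$ and $X=BY$. By \eqref{eq:half} and Young's inequality,
$\norm{Y\Omega}^2+\norm{Y^*\Omega}^2\le CM^{1/2}$. By Proposition~\ref{prop:KMS}(b),
\[
 \norm{X\Omega}+\norm{X^*\Omega}\le CM^{1/4}.
\]
Apply Lemma~\ref{lem:MW} with $r$ a sufficiently large fixed multiple of $M$. As in
the proof of Proposition~\ref{prop:decay}, the sum over $|y|>r$ is at most
$C\sum|z_n|\le CM^{1/2}$. So $|\omega(\delta_KX)|\le CM^{3/4}$. By
\eqref{eq:discrete}, $\omega(\delta_KX)$ differs from $\sum nz_nc_n$ by at most
$C\sum|z_n|$. Taking the supremum over $(z_n)$ gives
\[
 \sum_{M\le|n|<2M}n^2|c_n|^2\le CM^{3/2},\qquad\text{so}\qquad
 \sum_{M\le|n|<2M}|c_n|^2\le CM^{-1/2}.
\]
Summing over $M=1,2,4,\dots$ shows that $(c_n)$ is square summable.

The $c_n$ are the Fourier coefficients of the spectral measure of $U_\omega(x,t)$
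between $B^*\Omega$ and $\delta^2(A_0)\Omega$. This measure is therefore absolutely
continuous. Since the $B^*\Omega$ are dense, $\delta^2(A_0)\Omega$ lies in the
absolutely continuous subspace. By Theorem~\ref{th:projection} and
\eqref{eq:kernel} with $k=2$, these vectors are dense in $\Omega^\perp$. The
statement on $\LL$ is the case $(x,t)=(0,1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:return}]
Part (i) holds because weak operator convergence of a bounded family implies
convergence against every density matrix. For (ii), apply the average to $\Omega$.
The squared norm of the result is bounded by a double average, over $t$ and $t'$,
of the modulus of a connected two-point function. By \eqref{eq:mixing} this
function tends to $0$ as $|t-t'|\to\infty$. So the averages tend to $0$ on
$\Omega$, hence on the dense set $\pi_\omega(\UU)'\Omega$. They are uniformly
bounded, so they tend to $0$ strongly.
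\end{proof}

\appendix

\section{The eight-vertex $R$-matrix and proof of Theorem \ref{th:XYZ}}\label{app:XYZ}

Suppose first that at most one coupling is non-zero, say $J_1=J_2=0$. Then
$\sigma_0^3$ is conserved. Since $\omega$ is faithful, $\sigma^3_0\Omega$ is an
invariant vector that is not a multiple of $\Omega$.

Now suppose that at least two couplings are non-zero, and let
$h_J=\sum_jJ_j\,\sigma^j\otimes\sigma^j$. Adding a constant to $h_J$, or multiplying
it by a non-zero real number, changes neither the generalised Gibbs states nor
the conclusions. So it suffices to find $R$ satisfying (R1)--(R3) with $R'(0)$
equal to $h_J$ up to these operations.

We look for $R$ diagonal in the Bell basis
\[
 \psi^\pm=\tfrac1{\sqrt2}\big(|{\uparrow\downarrow}\rangle\pm|{\downarrow\uparrow}\rangle\big),\qquad
 \varphi^\pm=\tfrac1{\sqrt2}\big(|{\uparrow\uparrow}\rangle\pm|{\downarrow\downarrow}\rangle\big).
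\]
Such an $R$ commutes with each $\sigma^j\otimes\sigma^j$, so Remark~\ref{rem:schur}
applies. The class of Bell-diagonal solutions of (R1)--(R3) is preserved by the
rotations that permute the three axes. It is also preserved by conjugation with
$\sigma^j\otimes1$, which changes the signs of two couplings. Indeed this has the
same effect as conjugation with $1\otimes\sigma^j$, so the new equation (R2) is the
old one conjugated by $\sigma^j$ on the middle factor. We may therefore assume
that
\[
 J_1\ge J_2\ge J_3\ge0,\qquad J_2>0,\qquad J_1+J_2=2 .
\]

If $J_1=J_3$, use \eqref{eq:TB} with spin $1/2$. Otherwise put
$a_j=(J_j^2-J_3^2)^{1/2}$ for $j=1,2$, and
\[
 s=\frac{a_1+a_2}2\in(0,1],\qquad k=\frac{a_1-a_2}{a_1+a_2}\in[0,1].
\]
Then $ks^2=(J_1-J_2)/2$ and $s(1+k)=a_1$, whence
\[
 J_1=1+ks^2,\qquad J_2=1-ks^2,\qquad J_3^2=(1-s^2)(1-k^2s^2).
\]
Let $\sn$, $\cn$, $\dn$ be the Jacobi functions of modulus $k$, with real quarter
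period $\mathsf K$. For $k=0$ we have $\sn=\sin$, and for $k=1$ we have $\sn=\tanh$
and $\mathsf K=\infty$. Since $J_2>0$ excludes $k=s=1$, there is a finite
$\eta\in(0,\mathsf K]$ with $\sn\eta=s$. Then $J_3=\cn\eta\,\dn\eta$.

Baxter's solution of the Yang--Baxter equation (\cite[Chapter 10]{Baxter}; see
\cite{TF} for this parametrisation, in which we have reversed the sign of $u$)
states that
\[
 \begin{pmatrix}a&0&0&d\\0&c&b&0\\0&b&c&0\\d&0&0&a\end{pmatrix},\qquad
 a=\sn(\eta-u),\quad b=-\sn u,\quad c=\sn\eta,\quad d=k\,abc,
\]
satisfies (R2). Let $R(u)$ be this matrix divided by $c-b$. Its eigenvalues are
\[
 1\ \text{ on }\psi^-,\qquad \frac{s-\sn u}{s+\sn u}\ \text{ on }\psi^+,\qquad
 \frac{\sn(\eta-u)\,(1\mp ks\sn u)}{s+\sn u}\ \text{ on }\varphi^\pm .
\]
They are meromorphic, real for real $u$, and equal to $1$ at $u=0$. The relation
$R(u)R(-u)=1$ follows from the identity
\[
 \sn(\eta+u)\sn(\eta-u)\,(1-k^2s^2\sn^2u)=s^2-\sn^2u .
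\]
On $(-\eta,\eta]$ we have $s+\sn u>0$, so there is no pole, and $R(\eta)$ is the
projection onto $\psi^-$. Thus (R3) holds.

Finally, the eigenvalues of $R'(0)$ on $\psi^-,\psi^+,\varphi^+,\varphi^-$ are
\[
 0,\qquad-\frac{J_1+J_2}s,\qquad-\frac{J_1+J_3}s,\qquad-\frac{J_2+J_3}s .
\]
Those of $h_J+J_1+J_2+J_3$ are $0$, $2(J_1+J_2)$, $2(J_1+J_3)$ and $2(J_2+J_3)$.
Hence $R'(0)=-(h_J+J_1+J_2+J_3)/2s$, as required. \qed

\section{Remarks on almost local observables}\label{app:local}

Write $A=\sum_{r\ge0}A_r$, with $A_0=\mathbb P_0A$ and
$A_r=(\mathbb P_r-\mathbb P_{r-1})A\in\UU_{[-r,r]}$. Then $A\in\UU_\infty$ if and only
if $\norm{A_r}$ decays faster than any power of $r$. In that case the series
converges in every norm $\norm\cdot_p$, so $\Uloc$ is dense in $\UU_\infty$.

The generator of a short-range evolution is closed, and its norm on
$\UU_{[-r,r]}$ is $O(1+r)$. So its domain contains $\UU_\infty$.

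Let $D$ be the boost or a charge. Then $D$ enlarges supports by a bounded amount,
and its norm on $\UU_{[-r,r]}$ is $O(1+r^2)$. So $D$ extends to a continuous
derivation of $\UU_\infty$, and the commutation relations between these
derivations extend by density.

Let $\delta$ be a charge and $A$ a local observable. By \eqref{eq:LR},
$\norm{\tau^\delta_t(\delta^2A)}_p$ is bounded for $t$ in compact sets. Taylor's
formula with integral remainder then shows that $t\mapsto\tau_t^\delta(A)$ is
differentiable in every norm $\norm\cdot_p$. Consequently
\[
 \frac d{dt}\,\tau^\delta_{-t}\,D\,\tau^\delta_t(A)=\tau^\delta_{-t}\,[D,\delta]\,\tau^\delta_t(A).
\]
If $D$ is a charge, the right-hand side vanishes. Then $\tau_t^\delta$ commutes with
$D$ on the core $\Uloc$, and hence with the evolution generated by $D$. If
$D=\delta_K$, the right-hand side equals
$\tau^\delta_{-t}\,\delta^+\tau^\delta_t(A)=\delta^+A$. Integrating and using
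\eqref{eq:Kshift} gives \eqref{eq:boost}.

\end{document}
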